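# Continuity and truncation for every long-range percolation model in dimension at least two

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider independent translation-invariant long-range percolation on $\mathbb Z^d$ whose kernel is not supported on a line. We prove that if the model percolates, then it still percolates after all sufficiently long edges are deleted and the remaining weights are slightly decreased. We assume no decay, regularity or lattice symmetry. It follows that there is never an infinite cluster at criticality, including for the borderline decay $|x|^{-2d}$, and that the truncation problem has a positive answer for every such kernel.

## 1. Introduction

A *kernel* is a function $J:\mathbb Z^d\to[0,\infty)$ with $J(0)=0$ and $J(x)=J(-x)$. Under $\mathbb P_J$, each edge (unordered pair) $\{x,y\}$ is open independently with probability $1-e^{-J(x-y)}$. Let $\theta(J)$ be the probability that the cluster of $0$ is infinite, and put
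$$\beta_c(J)=\inf\{\beta:\theta(\beta J)>0\},\qquad J^R(x)=J(x)\mathbf 1_{\{|x|_\infty\le R\}}.$$

**Theorem 1.** *Let $J$ be a kernel whose support is not contained in a line. If $\theta(J)>0$, then $\theta(\beta J^R)>0$ for some $\beta<1$ and $R<\infty$.*

**Corollary 2.** *Let $J$ be a kernel whose support is not contained in a line.*

* *(a) $\theta(\beta_c(J)J)=0$.*
* *(b) $\beta_c(J^R)\to\beta_c(J)$ and $\theta(J^R)\to\theta(J)$ as $R\to\infty$.*
* *(c) If kernels $J_n$ converge to $J$ pointwise, then $\liminf\theta(J_n)\ge\theta(J)$. If $J$ is summable and the convergence holds in $\ell^1$, then $\theta(J_n)\to\theta(J)$.*

The hypothesis cannot be dropped. On $\mathbb Z$, finite-range models never percolate, and the kernel $|x|^{-2}$ has a discontinuous transition [AN].

### Previous results

**Continuity.** For $J(x)\asymp|x|^{-d-\alpha}$, the transition has been widely believed to be continuous for all $\alpha>0$ and $d\ge2$; see [H]. Berger [Be] proved this for $\alpha<d$, and Hutchcroft [H] made it quantitative. The lace expansion covers sufficiently spread-out kernels when $d>3\min(\alpha,2)$ [HHS]. Angel, de la Riva, Panagiotis and Shi [ARPS] treated exponentially decaying symmetric kernels in $d=2$.

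Kozma and Nitzan [KN] reduced the nearest-neighbour problem to a correlation inequality, which was proved in 2026 (see Section 2). Using it, Pei [P] proved (a) for kernels that are invariant under coordinate permutations and sign changes, are positive on nearest neighbours, and satisfy
$$\liminf_{n\to\infty}\ n^d\sum_{|x|_\infty>n}J(x)=0.$$
This covers $\alpha>d$. The case $\alpha=d$, which is the analogue of the discontinuous one-dimensional model, is explicitly left open in [P].

**Truncation.** The truncation problem asks whether $\beta_c(J^R)\to\beta_c(J)$. For symmetric summable kernels, this was proved by Meester and Steif [MS] under exponential decay, by Berger [Be] for $J\asymp|x|^{-s}$ with $d<s<2d$, and by Bäumler [Bä] for $J=O(|x|^{-2d})$. Hartarsky, Severo and Teixeira [HST] settled the non-summable case.

### What is new

Corollary 2(a) settles the remaining exponent $\alpha=d$ in every dimension $d\ge2$. It also removes all tail and symmetry assumptions. Corollary 2(b) solves the truncation problem for all summable kernels, and the same proof recovers the non-summable case. In particular, the "resilience" hypothesis in the theorems of [Bä] always holds.

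### The method

We start from the key idea of Bethuelsen and Namugera's work on the long-range contact process [BN, Section 4], which they trace to Grimmett and Hiemer [GH]. They measure the ability of a cluster to leave a region by the *total weight of its outgoing edges*, rather than by its number of boundary points. Survival forces this weight to be large. If much of it is carried by a single length scale, one obtains a finite-size criterion that survives truncation. In [BN], such a scale is supplied by an assumption on the tail of the kernel.

Our main observation (Lemma 5) is that no assumption is needed. If the outgoing weight is spread over many scales, then the shorter jumps land in disjoint regions and multiply the size of the cluster. This increases the weight available to the longer jumps. Iterating must eventually produce a single scale that carries large weight.

Section 4 replaces lattice symmetry by an extremal choice of coordinates, in the spirit of Martineau and Tassion [MT]. Sections 5 and 6 adapt the renormalisation of [KN], which builds on [GM]. The use of seeds at the landing points of long edges in Lemma 7 is close to the extension lemma of [P].

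## 2. Preliminaries

Until Section 7, fix $J$ as in Theorem 1, and write $\theta=\theta(J)>0$ and $\mathbb P=\mathbb P_J$. The support of $J$ generates a free abelian group of rank at least two, which contains the cluster of $0$. We may therefore assume that the support generates $\mathbb Z^d$, with $d\ge2$. Note that $\mathbb P$ is invariant under $x\mapsto-x$.

For a set $D$ of edges, "$X\leftrightarrow Y$ in $D$" means that an open path with edges in $D$, possibly of length zero, joins $X$ to $Y$. A vertex set used in place of $D$ stands for the edges *inside* it, that is, those with both endpoints in it.

Write $B_r=\{x:|x|_\infty\le r\}$ and $J(Z)=\sum_{z\in Z}J(z)$. For a linear functional $\varphi$, put $\|\varphi\|=\sum_i|\varphi(e_i)|$, so that $\|\varphi\|\le\delta$ implies $|\varphi|\le1$ on $B_{1/\delta}$. Sets such as $\{|\varphi|\le1\}$ are subsets of $\mathbb Z^d$.

### Results used

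We use Harris's inequality, ergodicity, the fact that oriented site percolation on $\mathbb N^2$ has critical value below one, and the following two results.

**Uniqueness** [AKN, GKM, GKN]. Almost surely there is exactly one infinite cluster $\mathcal C_\infty$. By ergodicity, it contains infinitely many points of every coordinate half-axis.

**The Kozma–Nitzan inequality.** For independent percolation on a finite graph with arbitrary edge probabilities in $[0,1]$, vertices $s,t$ and a nonempty vertex set $V$,
$$Q(s\leftrightarrow t)\ge Q(s\leftrightarrow V)\min_{v\in V}Q(v\leftrightarrow t).$$
This is Conjecture 1 of [KN]. It was proved in 2026 in work released by Anthropic and by OpenAI. A complete proof is in [G, Theorem 1]; see also [BR].

We use the following consequence. For any product measure $Q$ on the edges of $\mathbb Z^d$ and any vertex sets $O,V,T$,
$$Q(O\leftrightarrow T)\ge Q(O\leftrightarrow V)-\sup_{v\in V}Q(v\nleftrightarrow T),\tag{1}$$
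where $\sup\emptyset=0$. On a finite graph, (1) follows by joining new vertices $s$ and $t$ to $O$ and $T$ with edges of probability one. For finite $V$, exhaust $\mathbb Z^d$ by finite graphs. Finally, let $V$ increase.

### Routes and seeds

A *route* is a pair $(D,T)$ consisting of an edge set and a vertex set. It *succeeds* if $0\leftrightarrow T$ in $D$. Its *error* is
$$\operatorname{err}(D,T)=\mathbb P(0\in\mathcal C_\infty,\ 0\nleftrightarrow T\text{ in }D).$$
The route is *$r$-clear* if $D$ contains all edges inside $B_r$ and $T\cap B_r=\emptyset$.

For a finite set $S$, let $G_S$ be the event that all points of $S$ are connected in $S$. A *seed* is a finite set $S\ni0$ with $\eta(S):=\mathbb P(G_S)>0$. Put $q(S)=\mathbb P(S\cap\mathcal C_\infty=\emptyset)$. Every finite set lies in a seed, so there are seeds with $q(S)$ arbitrarily small.

**Lemma 3.** *Let $S$ be a seed.*

*(a) For any finite family of routes $(D_i,T_i)$,*
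$$\mathbb P(S\nleftrightarrow T_i\text{ in }D_i\text{ for all }i)\le q(S)+\eta(S)^{-1}\,\mathbb P(0\in\mathcal C_\infty,\text{ all the routes fail}).$$

*(b) There is a function $u_S(r)$, tending to $0$ as $r\to\infty$, such that every $r$-clear route satisfies*
$$\operatorname{err}(D,T)\le\mathbb P(S\nleftrightarrow T\text{ in }D)+u_S(r).$$

*Proof.* (a) Let $F$ be the event that $S$ meets an infinite cluster and $S\nleftrightarrow T_i$ in $D_i$ for all $i$. It does not depend on the edges inside $S$, so $\mathbb P(F\cap G_S)=\eta(S)\mathbb P(F)$. On $F\cap G_S$, we have $0\in\mathcal C_\infty$ and all the routes fail.

(b) Consider the event that every finite cluster meeting $S$ lies in $B_r$, and that any two points of $S\cap\mathcal C_\infty$ are connected in $B_r$. Call its probability $1-u_S(r)$. This tends to one by uniqueness. On this event, a point of $S$ connected to $T$ belongs to $\mathcal C_\infty$. If also $0\in\mathcal C_\infty$, that point is connected to $0$ in $B_r$, hence in $D$. ∎

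**Lemma 4 (square-root trick).** *For every $\varepsilon>0$ there is $\delta>0$ with the following property. If two routes are $(1/\delta)$-clear and $\mathbb P(0\in\mathcal C_\infty,\text{ both fail})\le\delta$, then one of them has error at most $\varepsilon$.*

*Proof.* Choose a seed with $q(S)\le\varepsilon^2/8$. Then choose $\delta$ with $\delta/\eta(S)\le\varepsilon^2/8$ and $u_S(1/\delta)\le\varepsilon/2$. By Harris's inequality and Lemma 3(a), the product of the two probabilities $\mathbb P(S\nleftrightarrow T_i\text{ in }D_i)$ is at most $\varepsilon^2/4$. Apply Lemma 3(b) to the smaller one. ∎

## 3. Exits with bounded overshoot

**Lemma 5.** *For every $\varepsilon>0$ there is $\delta>0$ with the following property. Let $\psi,\varphi$ be linear functionals with $\|\psi\|,\|\varphi\|\le\delta$, where $\psi=0$ is allowed. Suppose that*
$$\operatorname{err}\big(\{|\psi|\le1\},\{|\varphi|>1\}\big)\le\delta.$$
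*Then for some $t\ge1$,*
$$\operatorname{err}\big(\{|\psi|\le3,\ |\varphi|\le25t\},\{|\varphi|>t\}\big)\le\varepsilon.$$

*Proof.* Assume $\varepsilon\le\theta/4$ and put $a=\theta/8$. For $K\ge16$, let
$$r(K)=\lfloor\sqrt K/4\rfloor,\qquad g(K)=r(K)e^{-\sqrt K/2}+\frac4{a\,r(K)}.$$
Put $K_i=2^iK_0$, where $K_0$ is so large that $a\,r(K_0)\ge8$ and $\sum_{i\ge0}g(K_i)\le\varepsilon/2$.

Let $\delta_1=\varepsilon e^{-8K_0}/6$. Choose an event $L$, depending on finitely many edges, with $\mathbb P(L\,\triangle\,\{0\in\mathcal C_\infty\})\le\delta_1$. Take $\delta$ so small that these edges lie inside $B_{1/\delta}$ and that Lemma 4 gives error at most $\delta_1$.

**Step 1: large outgoing weight.** Let $C$ be the cluster of $0$ in $U=\{|\psi|\le1,|\varphi|\le1\}$. Put
$$T_{\rm near}=\{|\psi|\le1,\ 1<|\varphi|\le5\},\qquad T_{\rm far}=\{|\psi|\le1,\ |\varphi|>5\}.$$
If the route in the hypothesis succeeds, then so does $(U\cup T_{\rm near},T_{\rm near})$ or $(U\cup T_{\rm far},T_{\rm far})$. By Lemma 4, one of these has error at most $\delta_1$. If it is the near route, take $t=1$. Assume from now on that it is the far route.

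Let $\mu=J(\{|\psi|\le2,|\varphi|\ge4\})$. Since $\delta_1<\theta$, we have $\mu\in(0,\infty]$. Put $M=\max(1,8K_0/\mu)$. We claim that
$$\mathbb P(0\in\mathcal C_\infty,\ |C|<M)\le\varepsilon/2.\tag{2}$$
This is trivial if $M=1$. Otherwise, on $\{|C|<M\}$, the edges from $C$ to $T_{\rm far}$ have total weight at most $|C|\mu\le8K_0$. Conditioning on the edges inside $U$ gives
$$e^{-8K_0}\,\mathbb P(L,\ |C|<M)\le\mathbb P(L,\text{ the far route fails})\le2\delta_1.$$
So the left side of (2) is at most $(1+2e^{8K_0})\delta_1\le\varepsilon/2$.

**Step 2: separated scales.** Put $M_0=M/2$, so that $M_0\mu\ge4K_0$. The intervals $[4b\,25^k,20b\,25^k)$, with $k\ge0$ and $b\in\{1,5\}$, partition $[4,\infty)$. Hence for one choice of $b$, writing $w_k=b\,25^k$, there are finite sets
$$Z_k=-Z_k\subset\{|\psi|\le2,\ 4w_k\le|\varphi|<20w_k\},$$
all but finitely many empty, such that $M_0\sum_kJ(Z_k)\ge K_0$.

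Let $\Sigma=\{|\psi|\le2\}$. For $x\in\Sigma$ and $j\ge0$, define
$$U_j(x)=\{y:|\psi(y)|\le3,\ |\varphi(y-x)|\le w_j\},\qquad N_j(x)=\{y\in\Sigma:x\leftrightarrow y\text{ in }U_j(x)\}.$$
Then $C\subset N_0(0)$. By (2) and central symmetry, each of $C\cap\{\psi\ge0\}$ and $C\cap\{\psi\le0\}$ has at least $M_0$ points with probability at least $\theta/4$. Translate by $x$, and use the half on which $\psi$ has sign opposite to $\psi(x)$. This gives
$$\mathbb P(|N_0(x)|\ge M_0)\ge2a\qquad(x\in\Sigma).\tag{3}$$

**Step 3: iteration.** We construct integers $0=j_0<j_1<\cdots$ and numbers $M_i>0$ such that, with $E_i(x)=\{|N_{j_i}(x)|\ge M_i\}$,
$$M_i\sum_{k\ge j_i}J(Z_k)\ge K_i,\qquad \mathbb P\big(E_0(x)\setminus E_i(x)\big)\le\sum_{l<i}g(K_l)\quad(x\in\Sigma).\tag{4}$$
This holds for $i=0$. Suppose it holds for $i$, and write $j=j_i$, $K=K_i$ and $r=r(K)$. By (3) and (4), $\mathbb P(E_i(x))\ge a$ for every $x\in\Sigma$.

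For $k\ge j$, a *$k$-jump from $x$* is an open edge $\{y,y+z\}$ with $y\in N_j(x)$, $z\in Z_k$ and $y+z\in\Sigma$. Its *landing point* $y'=y+z$ satisfies
$$3w_k\le|\varphi(y'-x)|\le21w_k.\tag{5}$$
In particular, $y'\notin U_j(x)$.

For $y\in\Sigma$ and $z\in Z_k$, at least one of $y\pm z$ lies in $\Sigma$. Thus, conditionally on the edges inside $U_j(x)$ and on the event $E_i(x)$, the probability that there is no $k$-jump with $k$ in a given set $I\subset[j,\infty)$ is at most
$$\exp\Big(-\tfrac12M_i\sum_{k\in I}J(Z_k)\Big).\tag{6}$$

*Case A: $M_iJ(Z_k)\ge\sqrt K$ for some $k\ge j$.* Take $t=w_k$. By (5), a $k$-jump from $0$ makes the required route succeed. By (2), (4) and (6), its error is at most
$$\varepsilon/2+\sum_{l<i}g(K_l)+e^{-\sqrt K/2}\le\varepsilon.$$
This proves the lemma, and the iteration stops.

*Case B: $M_iJ(Z_k)<\sqrt K$ for all $k\ge j$.* Starting at $j$, greedily form consecutive intervals of integers $I_1,\dots,I_r$ with
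$$\sqrt K\le M_i\sum_{k\in I_l}J(Z_k)<2\sqrt K.$$
This is possible because $2r\sqrt K\le K/2$. Put $j_{i+1}=1+\max I_r$ and $M_{i+1}=arM_i/2\ge4M_i$. Since $M_i\sum_{k\ge j_{i+1}}J(Z_k)\ge K/2$, the first part of (4) holds for $i+1$.

For the second part, fix $x\in\Sigma$ and reveal all edges with an endpoint in $U_j(x)$. By (6), the probability that $E_i(x)$ holds but some $I_l$ has no jump is at most $re^{-\sqrt K/2}$.

When every $I_l$ has a jump, choose a $k_l$-jump with $k_l\in I_l$, and call its landing point $y_l$. By (5),
$$U_j(y_l)\subset\{y:|\psi(y)|\le3,\ 2w_{k_l}\le|\varphi(y-x)|\le22w_{k_l}\}.$$
These sets are disjoint from each other and from $U_j(x)$, and they lie in $U_{j_{i+1}}(x)$. So the events $E_i(y_l)$ are conditionally independent, and each has probability at least $a$.

By Chebyshev's inequality, at least $ar/2$ of these events occur, except with probability $4/(ar)$. When they do, $E_{i+1}(x)$ holds, because $N_{j_{i+1}}(x)$ contains the disjoint sets $N_j(y_l)$. Hence $\mathbb P(E_i(x)\setminus E_{i+1}(x))\le g(K)$, which completes (4) for $i+1$.

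The $j_i$ increase strictly, and only finitely many $Z_k$ are nonempty. By the first part of (4), Case B cannot occur forever. ∎

## 4. Moves in every direction of a plane

Below, $|\cdot|$ denotes the Euclidean norm on $\mathbb R^2$, and $A=10^9$.

**Proposition 6.** *For every $\varepsilon>0$ there is a linear map $\pi:\mathbb R^d\to\mathbb R^2$, with $|\pi x|\le\varepsilon|x|_\infty$, such that for every unit vector $u\in\mathbb R^2$,*
$$\operatorname{err}\big(\{|\pi|\le A\},\{u\cdot\pi\ge1\}\big)\le\varepsilon.$$

*Proof.* It suffices to find, for every $\varepsilon>0$, a map with $|\pi x|\le800\varepsilon|x|_\infty$ and
$$\operatorname{err}\big(\{|\pi|\le A\},\{|u\cdot\pi|\ge1\}\big)\le\varepsilon\quad\text{for all unit }u.\tag{7}$$
Indeed, the two routes with targets $\{\pm u\cdot\pi\ge1\}$ have equal errors by central symmetry. By Lemma 4, these errors tend to zero with $\varepsilon$, uniformly in $u$.

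Let $\delta_1\le\varepsilon$ be given by Lemma 5 for $\varepsilon$. Let $\delta_2\le\delta_1/3$ be given by Lemma 4 for $\delta_1$.

Since $\mathcal C_\infty$ meets each half-axis infinitely often, there is $N$ such that $\operatorname{err}(B_N,\{ke_i:k>d/\delta_2\})\le\delta_1$ for every $i$. Consequently,
$$\operatorname{err}(B_N,\{|\varphi|>1\})\le\delta_1\quad\text{whenever }\|\varphi\|>\delta_2.\tag{8}$$

**The first direction.** For every $n$, we have $\operatorname{err}(\mathbb Z^d,\{|x_1|>n\})=0$. Apply Lemma 5 to the pair $(0,x_1/n)$ with $n$ large, and rescale. We obtain a positive multiple $\psi$ of $x_1$ such that
$$\|\psi\|\le\min(1/N,\delta_2/100),\qquad \operatorname{err}(\{|\psi|\le1\},T)\le\delta_2,\qquad T:=\{|\psi|>1/25\}.\tag{9}$$

**A nearly thinnest strip.** Let $\mathcal A$ be the set of linear functionals $\varphi$ with
$$\|\varphi\|\le\delta_2,\qquad\operatorname{err}\big(\{|\psi|\le1,|\varphi|\le1\},T\big)\le\delta_1.\tag{10}$$
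By (9) and monotone convergence, $bx_2\in\mathcal A$ for all small $b>0$. Hence $b^*=\sup_{\varphi\in\mathcal A}\varphi(e_2)$ lies in $(0,\delta_2]$. Fix $\varphi\in\mathcal A$ with $\varphi(e_2)>b^*/2$.

For $|s|\le100$, put $\varphi_s=2\varphi+s\psi$. Then $\|\varphi_s\|\le3\delta_2\le\delta_1$. Also $\varphi_s(e_2)>b^*$, so $\varphi_s\notin\mathcal A$. We claim that
$$\operatorname{err}\big(\{|\psi|\le1\},\{|\varphi_s|>1\}\big)\le\delta_1.\tag{11}$$

If $\|\varphi_s\|>\delta_2$, this follows from (8). Otherwise, consider the route in (11) together with the route $(\{|\psi|\le1,|\varphi_s|\le1\},T)$. Both are $(1/\delta_2)$-clear, and one of them succeeds whenever the route in (9) does. The second has error greater than $\delta_1$, because $\varphi_s\notin\mathcal A$. So Lemma 4 gives (11).

By Lemma 5, for each $|s|\le100$ there is $t_s\ge1$ with
$$\operatorname{err}\big(\{|\psi|\le3,|\varphi_s|\le25t_s\},\{|\varphi_s|>t_s\}\big)\le\varepsilon.\tag{12}$$

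We now choose a linear map $f:\mathbb R^d\to\mathbb R^2$. For each unit vector $u=(u_1,u_2)$, we select one of the routes (10) and (12), and bound $|u\cdot f|$ at the endpoint of a successful path.

**Case 1: $t_s\le10^5$ for all $|s|\le100$.** Take $f=(\psi,\varphi)$.

* If $|u_1|\ge50|u_2|$, route (10) gives $|u\cdot f|\ge|u_1|/25-|u_2|\ge|u_1|/50\ge1/100$.
* Otherwise take $s=2u_1/u_2$. Then $u\cdot f=u_2\varphi_s/2$, so route (12) gives $|u\cdot f|\ge|u_2|/2\ge1/102$.

**Case 2: $t_s>10^5$ for some $|s|\le100$.** Fix this $s$ and take $f=(\psi,\varphi_s/t_s)$.

* If $|u_2|\ge6|u_1|$, route (12) gives $|u\cdot f|\ge|u_2|-3|u_1|\ge|u_2|/2\ge1/4$.
* Otherwise use route (10), on which $|\varphi_s|\le102$. It gives $|u\cdot f|\ge|u_1|(1/25-612/10^5)\ge|u_1|/50\ge1/350$.

In both cases, the domains of the routes used lie in $\{|f|\le2\cdot10^6\}$, and both coordinates of $f$ have norm at most $\varepsilon$. Therefore $\pi=400f$ satisfies (7). ∎

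## 5. Gluing

**Lemma 7.** *For every $\varepsilon\in(0,1)$ there are a seed $S$ with $q(S)<\varepsilon^3/2$ and a number $\delta\in(0,1)$ with the following property. Let $Q$ be a product measure on the edges, let $\beta\in[1/2,1]$, and let $O,W,T$ be vertex sets with $O\cap(W+S)=\emptyset$. Suppose that:*

* *(G1) every edge $\{y,z\}$ meeting $W+S$ has probability at most $1-e^{-J(y-z)}$, and has probability exactly $1-e^{-\beta J(y-z)}$ if it lies inside $x+S$ for some $x\in W$;*
* *(G2) $Q(O\leftrightarrow W)\ge1-\delta$;*
* *(G3) $Q(x+S\leftrightarrow T)\ge1-\varepsilon^3$ for all $x\in W$.*

*Then $Q(O\leftrightarrow T)\ge1-5\varepsilon$.*

*Proof.* Let $\Lambda=\sum_xJ(x)$. If $\Lambda=\infty$, then $\theta=1$. In that case take $S=\{0\}$ and $\delta=\varepsilon$, and apply (1).

Assume $\Lambda<\infty$, and take any seed with $q(S)<\varepsilon^3/2$. Put $\eta=\mathbb P_{\beta J}(G_S)$ and $m=\lceil1/(\eta\varepsilon)\rceil$. Let $m_0\ge m$ be the value of $m$ at $\beta=1/2$. Write $W^+=W+S$.

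*Many entrance points.* Let $C$ be the set of vertices connected to $O$ in $\mathbb Z^d\setminus W^+$. Let $X$ be the set of points of $W^+$ with an open edge to $C$. Given $C$, the events $\{y\in X\}$ are independent, with probabilities $1-e^{-\lambda_y}$ for some $\lambda_y\le\Lambda$.

Put $c=1/(2+2\Lambda)$. Since $1-e^{-\lambda}\ge\lambda/(1+\lambda)$,
$$\mathbb E_Q[e^{-|X|}\mid C]\le\exp\Big(-c\sum_y\lambda_y\Big)=Q(X=\emptyset\mid C)^c.$$
Jensen's inequality and (G2) give $\mathbb E_Qe^{-|X|}\le\delta^c$. Choose $\delta$ so that $e^{m_0|S|^3}\delta^c\le\varepsilon$. Then $|X|\ge m|S|^3$, except with probability $\varepsilon$.

The translates of $S$ that meet a given translate cover at most $|S|^3$ points. So when $|X|\ge m|S|^3$, we can greedily choose, as a function of $X$, disjoint sets $S_1,\dots,S_m$ of the form $x+S$ with $x\in W$, each meeting $X$.

*A good entrance point.* Let $\xi$ be the configuration inside $W^+$, which is independent of $X$. Put
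$$V(\xi)=\{v\in W^+:Q(v\nleftrightarrow T\mid\xi)\le\varepsilon\}.$$
Fix $S'=x+S$ with $x\in W$. On $G_{S'}$, every $v\in S'$ satisfies $Q(v\nleftrightarrow T\mid\xi)=Q(S'\nleftrightarrow T\mid\xi)$. Moreover, $G_{S'}$ is independent of $\{S'\nleftrightarrow T\}$. Markov's inequality and (G3) give
$$Q\big(G_{S'},\ S'\not\subset V(\xi)\big)\le\varepsilon^{-1}Q(G_{S'},\ S'\nleftrightarrow T)\le\eta\varepsilon^2.$$
Given $X$, the probability that no $S_l$ is contained in $V(\xi)$ is therefore at most $(1-\eta)^m+m\eta\varepsilon^2\le3\varepsilon$.

Hence $Q(O\leftrightarrow V(\xi))\ge1-4\varepsilon$. Apply (1) to the product measure $Q(\cdot\mid\xi)$, and average over $\xi$. ∎

**Lemma 8.** *For every $\varepsilon\in(0,1)$ there is $\delta>0$ with the following property. Suppose that $(D,W)$ and $(D,T)$ are $(1/\delta)$-clear and that $\operatorname{err}(D,W)\le\delta$. Suppose also that, for every $x\in W$, the set $D$ contains all edges inside $x+B_{1/\delta}$ and $\operatorname{err}(D-x,T-x)\le\delta$. Then $\operatorname{err}(D,T)\le6\varepsilon$.*

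*Proof.* Take $S$ and $\delta_0$ from Lemma 7, and a seed $O$ with $q(O)<\delta_0/2$. Let $Q$ be $\mathbb P$ with all edges outside $D$ closed.

For small $\delta$, both $S$ and $O-S$ lie in $B_{1/\delta}$. Then $O\cap(W+S)=\emptyset$, and (G1) holds with $\beta=1$. For small $\delta$, Lemma 3(a) also gives (G3), and (G2) with $\delta_0$. Thus $\mathbb P(O\nleftrightarrow T\text{ in }D)\le5\varepsilon$. Conclude by Lemma 3(b), taking $u_O(1/\delta)\le\varepsilon$. ∎

Let $\gamma$ be a finite nearest-neighbour path in $\mathbb Z^2$ starting at $0$, viewed as a polygonal curve. Given a linear map $\pi:\mathbb R^d\to\mathbb R^2$, let $D_\gamma^\pi$ consist of the edges $\{x,y\}$ such that $|\pi x-\pi y|\le1$ and both $\pi x$ and $\pi y$ are within distance $1$ of $\gamma$. Let $T_\gamma^\pi$ consist of the vertices whose image is within distance $1$ of the end of $\gamma$.

**Proposition 9.** *There are linear maps $\pi_n\to0$ such that $\operatorname{err}(D_\gamma^{\pi_n},T_\gamma^{\pi_n})\to0$ for every fixed $\gamma$.*

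*Proof.* Let $\sigma_n$ be the map from Proposition 6 with $\varepsilon=1/n$. Put $\rho=A^2$ and $\pi_n=\sigma_n/(2\rho)$. Let $0=z_0,z_1,\dots,z_m$ be the successive points at spacing $1/2$ along the dilated curve $2\rho\gamma$. Suppressing $n$, write
$$D=D_\gamma^{\pi_n},\qquad W_i=\{x:|\sigma_nx-z_i|\le\rho\}.$$
Then $W_m\subset T_\gamma^{\pi_n}$. For $x\in W_i$, the set $D$ contains every edge inside $x+\{|\sigma_n|\le A\}$. We claim that
$$\operatorname{err}(D-x,W_{i+1}-x)\le1/n\qquad(x\in W_i).\tag{13}$$

This is trivial if $x\in W_{i+1}$. Otherwise write $z_{i+1}-\sigma_nx=hu$, where $|u|=1$ and $\rho<h\le\rho+1/2$. If $|\sigma_ny|\le A$ and $u\cdot\sigma_ny\ge1$, then
$$|\sigma_n(x+y)-z_{i+1}|^2\le h^2-2h+A^2\le\rho^2.$$
So Proposition 6 gives (13).

We now show by induction on $i$ that $\operatorname{err}(D,W_i)\to0$. The error is zero whenever $|z_i|\le\rho$, and in particular for $i=0$. If $|z_i|\le\rho$, the statement for $i+1$ is (13) with $x=0$. In the remaining case, $|z_i|>\rho$ and $|z_{i+1}|>\rho$. Then $W_i$ and $W_{i+1}$ avoid any fixed box for large $n$, and Lemma 8 with (13) gives the inductive step. ∎

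## 6. Proof of Theorem 1

### The finite-range kernel

Fix $\varepsilon>0$ such that oriented site percolation on $\mathbb N^2=\{0,1,\dots\}^2$ percolates at density $1-12\varepsilon$. Take $S$ and $\delta$ from Lemma 7. Choose an integer $N$ with $(1-\delta)^N\le\varepsilon$, and put $\ell=10(N+2)$.

By Proposition 9 and Lemma 3(a), there is a linear map $\pi$, with $|\pi|\le1/2$ on $S$, such that
$$\mathbb P(S\leftrightarrow T_\gamma^\pi\text{ in }D_\gamma^\pi)>1-\varepsilon^3$$
for each of the finitely many paths $\gamma$ with at most $3\ell$ steps. Each of these events is an increasing union of events depending on finitely many edges of $D_\gamma^\pi$. The inequalities therefore persist for the kernel
$$J'(z)=\beta J^R(z)\mathbf 1_{\{|\pi z|\le1\}},$$
for some $\beta\in[1/2,1)$ and some $R$ with $S-S\subset B_R$. Note that $J'=\beta J$ on $S-S$.

We will show that $\theta(J')>0$. For the rest of this section, we work under $\mathbb P_{J'}$ and discard edges of weight zero. Every edge then has $\pi$-length at most $1$. Translation invariance gives the following property.

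> **(∗)** Let $\gamma$ be a path in $\mathbb Z^2$ with at most $3\ell$ steps, starting within sup-distance $1/2$ of $\pi x$. With probability at least $1-\varepsilon^3$, there is an open path from $x+S$ whose vertices have images within sup-distance $3/2$ of $\gamma$, and whose last vertex has image within sup-distance $3/2$ of the end of $\gamma$.

### Geometry

The *midpoint* of an edge $\{x,y\}$ is $(\pi x+\pi y)/2$. For $v\in\mathbb N^2$, the *hub* $H_v$ consists of the edges with midpoint in $\ell v+[-10,10)^2$.

A *link* is a pair $f=(v,v+e_i)$ with $i\in\{1,2\}$. Give the plane coordinates $(s,s')$ adapted to $f$: the origin is $\ell v$, the $i$-th coordinate is $s$, and the other is $s'$. A vertex has the coordinates of its image under $\pi$. For $1\le j\le N$, define:

* the *layer* $F_f^j$, consisting of the edges with midpoint in $[10j,10j+10)\times[-10,10)$;
* the *gate* $W_f^j=\{10j+5\le s\le10j+6,\ |s'|\le2\}$;
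* the vertex set $V_f^j=\{10j+5\le s\le10N+9,\ |s'|\le2\}$.

The *lane* $L_f$ consists of the edges in the layers of $f$ whose endpoints both satisfy $s\le10N+9$ and $|s'|\le2$.

All hubs and layers are pairwise disjoint. Every edge meeting $W_f^j+S$ belongs to $F_f^j$, and every edge meeting $V_f^j$ belongs to a layer of $f$. Both of these vertex sets are disjoint from $S$.

### Exploration

We reveal whole hubs and layers, with each choice depending only on the states already revealed. Unrevealed edges therefore keep their product law.

A link $f$ is *ready at $j$* if two conditions hold:

* among its layers, exactly $F_f^1,\dots,F_f^{j-1}$ have been revealed;
* given the revealed states, the probability that $S\leftrightarrow W_f^j$ using revealed edges and $F_f^j$ is at least $1-\delta$.

Revealing edges outside the layers of $f$ preserves readiness.

List $\mathbb N^2$ in order of nondecreasing coordinate sum. We *try* $v$ if $v=0$, or if some link into $v$ is ready. To try $v$, proceed as follows.

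1. If $v\ne0$, choose a ready link $f^-$ into $v$ and reveal its remaining layers.
2. Reveal $H_v$. Let $\mathcal R$ be the set of all edges revealed so far.
3. For each of the two links $f$ out of $v$, define
$$E_j=\{S\leftrightarrow W_f^j\text{ in }\mathcal R\cup F_f^1\cup\dots\cup F_f^j\}.$$
Let $Y_j$ be the conditional probability of $E_j$ given the states in $\mathcal R\cup F_f^1\cup\dots\cup F_f^{j-1}$. Reveal the layers of $f$ in order, stopping just before the first layer $j$ with $Y_j\ge1-\delta$. If such a $j$ exists, $f$ is ready at $j$.

The try *succeeds* if both outgoing links become ready.

**Claim.** *Given the history before a try, it succeeds with probability at least $1-12\varepsilon$.*

*Proof.* Fix the history and an outgoing link $f$. The history determines the set $\mathcal R$, which contains no layer of $f$. Let $Q$ be the conditional law of the configuration given this history, with all edges outside $\mathcal R\cup L_f$ closed. It is a product measure. We first show that
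$$Q(S\leftrightarrow V_f^N)\ge1-5\varepsilon.\tag{14}$$

For $v=0$, apply (∗) to the path along the axis of $f$ from $s=0$ to $s=10N+7$.

For $v\ne0$, suppose that $f^-$ is ready at $k$. We apply Lemma 7 with $O=S$, $W=W_{f^-}^k$ and $T=V_f^N$. Condition (G1) holds because $F_{f^-}^k$ lies in $\mathcal R$ and was unrevealed before the try. Condition (G2) is readiness.

To check (G3), fix $x\in W$. Let $\gamma$ start at a lattice point nearest to $\pi x$, move sideways to the axis of $f^-$, follow that axis to $\ell v$, and then follow the axis of $f$ to $s=10N+7$. It has at most $3\ell$ steps.

An edge whose endpoints have images within sup-distance $3/2$ of $\gamma$ has its midpoint within sup-distance $2$ of $\gamma$. It therefore lies in $F_{f^-}^k\cup\dots\cup F_{f^-}^N$, in $H_v$, or in a layer of $f$. In the last case it lies in $L_f$. None of these edges was revealed before the try, so they have their original law under $Q$. The last vertex of the path supplied by (∗) lies in $V_f^N$. This proves (G3), and hence (14).

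Next, an open path from $S$ to $V_f^N$ in $\mathcal R\cup L_f$ forces all of $E_1,\dots,E_N$. To see this, stop the path when it first enters $V_f^j$. The entering edge lies in the lane, so the preceding vertex has $s<10j+5$. The entrance point is therefore in $W_f^j$. Every lane edge used up to that moment has midpoint with $s<10j+6$, so it lies in one of the first $j$ layers. Thus $E_j$ holds.

Finally, successive conditioning on the layers shows that $\bigcap_{j\le N}\big(E_j\cap\{Y_j<1-\delta\}\big)$ has conditional probability at most $(1-\delta)^N\le\varepsilon$. Together with (14), this shows that $f$ fails to become ready with probability at most $6\varepsilon$. Summing over the two links proves the claim. ∎

Give a site of $\mathbb N^2$ the value $0$ if it is tried and fails, and the value $1$ otherwise. By the claim, these values stochastically dominate independent Bernoulli variables with parameter $1-12\varepsilon$. So with positive probability there is an infinite oriented path of ones from $0$. By induction along this path, all its sites are tried and succeed. Hence infinitely many links become ready.

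If $f$ is ready at $j$, then revealed open edges connect $S$ to an endpoint of an edge in $F_f^j$, since otherwise the gate could not be reached. Thus, with positive probability, $S$ is connected to infinitely many vertices. Since $S$ is finite, $\theta(\beta J^R)\ge\theta(J')>0$. This proves Theorem 1. ∎

## 7. Proof of Corollary 2

The support of $J$ contains two linearly independent vectors, so $\beta_c(J)<\infty$ by comparison with the square lattice. If $\theta(\beta_c(J)J)>0$, Theorem 1 gives percolation at a smaller parameter, a contradiction. This proves (a).

Clearly $\beta_c(J^R)\ge\beta_c(J)$. For $\beta>\beta_c(J)$, Theorem 1 applied to $\beta J$ gives $\beta_c(J^R)\le\beta$ for all large $R$. This proves the first assertion of (b).

For the lower bound in (c), we may assume that $\theta(J)>0$ and restrict to the group generated by the support of $J$. Put $I_k=(1-1/k)J^k$. In the standard monotone coupling, the configurations $\omega_k$ for $I_k$ increase to the configuration $\omega$ for $J$. By Theorem 1 and ergodicity, some $\omega_{k_0}$ almost surely has an infinite cluster.

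If $0$ is in the infinite cluster of $\omega$, then by uniqueness a finite $\omega$-open path joins $0$ to an infinite cluster of $\omega_{k_0}$. This path is open in $\omega_k$ for all large $k$. Hence $\theta(I_k)\uparrow\theta(J)$.

If $J_n\to J$ pointwise, then for each fixed $k$ we have $J_n\ge I_k$ for all large $n$. Therefore $\liminf\theta(J_n)\ge\theta(J)$. Taking $J_n=J^n$ completes (b).

Finally, whether the cluster of $0$ has at least $m$ vertices can be decided by exploring the edges at fewer than $m$ vertices. The probability of this event is therefore an $m$-Lipschitz function of the kernel in $\ell^1$. As the infimum of these functions, $\theta$ is upper semicontinuous in $\ell^1$. This completes (c). ∎
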